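# On embeddings of wavelet coorbit spaces and decoupling for nilpotent orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the sharp $\ell^qL^p$ decoupling exponents, $2\le q\le p<\infty$, for the orbits of graded nilpotent groups of affine maps. The group may be non-abelian, and the dilations may have arbitrary positive weights. The exponent is an explicit maximum over graded subspaces.

We show that these exponents govern the embeddings between wavelet coorbit spaces of nested dilation groups, provided the boundary of the frequency support is stratified by contractions. For such groups we obtain the exact threshold for $p>2$, where the general necessary and sufficient criteria do not match. A further consequence is the sharp mean value theorem for translation invariant monomial systems in boxes with unequal sides.

## 1. Introduction

The coorbit method of Feichtinger and Gröchenig [10] produces a scale of function spaces from an integrable group representation. For a closed group $H\le \mathrm{GL}(d,\mathbb R)$ it leads to the *wavelet coorbit spaces* $\mathrm{Co}(L^{p,q}_v)$. These measure the decay of the coefficients of a function with respect to the wavelets $|\det h|^{1/2}\psi(h^\top(\cdot-x))$. Suppose that $H$ acts properly and cocompactly on an open conull set $\mathcal O$ of frequencies. By [13, Theorem 5.5], the coorbit norm is then equivalent to the Besov-type norm

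$$\|f\|_{H,\chi}=\Big(\sum_i\chi(h_i)^q\,\|\mathcal F^{-1}(\varphi_i\widehat f\,)\|_p^q\Big)^{1/q},\qquad \chi=v\,|\det|^{\frac1q-\frac12},\tag{1.1}$$

where $(\varphi_i)$ is a partition of unity subordinate to a cover $(h_iQ)$ of $\mathcal O$.

To compare two wavelet systems, one needs to know when a coorbit space of the first embeds into one of the second. For $p>2$ this leads to a decoupling problem for the orbits of nilpotent subgroups of $H$, which is solved in the present paper.

### 1.1. Previous work

First, the *equality* of coorbit spaces is a question of coarse geometry. This was shown by Führ and Koch [12] for irreducible representations, and by Führ, van Velthoven and Voigtlaender [14] for reducible ones.

Second, *embeddings* were studied by Voigtlaender [23, 24] and, for shearlet groups, by Führ and Koch [11]. The criteria of [23] are complete for restricted ranges of $p$, or under additional assumptions on the covers. The gap in the range $2<p<\infty$ is raised as a problem in [24]. For Besov spaces on light cones, Békollé, Bonami, Garrigós and Ricci [2] related such embeddings to the inequality of Wolff [25].

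Third, sharp decoupling inequalities are known for paraboloids [5], moment curves [6], the Parsell–Vinogradov and Arkhipov–Chubarikov–Karatsuba systems [16, 17], and systems of quadratic forms [15]. Each of these manifolds is an orbit of an abelian group, cut into pieces by isotropic dilations of that group. Guo and Zorin-Kranich [17, Section 1] ask about general monomial systems and about the translation-dilation invariant systems of [21]. The coorbit problem requires more, since it involves non-abelian groups and unequal weights.

### 1.2. Aims and contributions

Let $N$ be a group of affine maps of a vector space $V$ that acts freely at $0$ and is contracted by dilations $a_t$. Write $\mathsf h$ for homogeneous dimension. For a graded subspace $E$, let $\mathfrak n_E$ be the Lie algebra of the stabilizer of $E$. Let $\mathfrak n^E$ be that of the elements mapping $E$ to a parallel subspace. Our main result (Theorem 4.6) is that the $\ell^qL^p$ decoupling constant for the boxes $na_tB$, $n\in N$, grows with exponent

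$$\gamma(p,q)=\max_E\Big[\Big(\frac12-\frac1q\Big)\mathsf h(\mathfrak n^E)+\frac12\,\mathsf h(\mathfrak n_E)-\frac1p\,\mathsf h(E)\Big],\qquad 2\le q\le p<\infty.\tag{1.2}$$

Every graded nilpotent group admits such actions. The theorem contains the decoupling theorems quoted above in this range of exponents, and its proof uses none of them. We know of no earlier general result for non-abelian groups or for unequal weights.

Theorem 5.4 applies (1.2) to dilation groups $H_1\le H_2$. The coorbit space of $H_2$ embeds into that of $H_1$ if, at each boundary frequency, the growth rate of the weight along a contraction exceeds the local exponent $\gamma$. It does not embed if the rate is smaller at one such frequency. The case of equality is not decided. The theorem also assumes that contractions exist, which excludes the standard shearlet groups.

### 1.3. Technical overview

Suppose that the true exponent exceeds $\gamma$, and consider a nearly extremal function that is large on a set $X$. If the exponent is differentiable in $1/p$, then the sets on which the pieces of the function are large grow in volume at a fixed rate $\beta$. Local $L^2$ orthogonality gives a lower bound for $\beta$ in terms of entropies of projections of $X$.

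The difficulty is a matching upper bound. For unequal weights, entropy can pass between directions of different weight, and Brascamp–Lieb inequalities do not control this transfer. We instead estimate the growth *backwards* in scale, which involves only an $N$-invariant flag. The backward rate turns out to be smaller than $\beta$ at every step. This forces a nonnegative potential to become negative.

Several tools are borrowed. The broad–narrow alternative is due to Bourgain and Guth [7], and its version for varieties appears in [16]. Lemma 2.6 adapts quantitative stratification [9]. Averaging entropies over scales goes back to [19], and submodularity under nonconformal scaling is exploited in [3]. Lemma 3.4 uses Harder–Narasimhan filtrations as in [8], in place of the Brascamp–Lieb inequalities [4] used in [15]. Lemma 5.2 is the Pramanik–Seeger iteration [22]. Entropy was recently used in a different way for the paraboloid in $\mathbb R^3$ [20].

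### 1.4. Organization

Section 2 introduces graded actions and proves the lower bound. Section 3 contains the entropy estimates, and Section 4 the decoupling theorem. Coorbit spaces are treated in Section 5. Standard facts are collected in the appendices.

### Notation

Logarithms are to base $2$. The Euclidean unit ball is $B$, the volume of $K$ is $|K|$, and $\operatorname{spec}f=\operatorname{supp}\widehat f$. The linear part of an affine map $n$ is $\bar n$. The symbols $\lesssim$ and $\asymp$ denote estimates up to constants.

## 2. Graded affine actions

This section formulates the decoupling problem, proves the lower bound, and treats families concentrated near a subvariety.

### 2.1. Graded actions

Let $V=\mathbb R^d=\bigoplus_{0<\lambda\le\Lambda}V_\lambda$ be an orthogonal decomposition with $V_\Lambda\ne0$. Let $a_t$ act on $V_\lambda$ as $2^{-\lambda t}$. A subspace $E$ is *graded* if it is invariant under all $a_t$, and then $\mathsf h(E)=\sum_\lambda\lambda\dim(E\cap V_\lambda)$.

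**Definition 2.1.** A *graded action* is a closed connected group $N$ of affine maps of $V$ such that:

1. $a_t$ normalizes $N$, and $a_tna_{-t}\to e$ as $t\to\infty$ for all $n\in N$;
2. no element $n\neq e$ fixes $0$.

The Lie algebra $\mathfrak n$ is then graded by positive weights. An element $Y$ of weight $\mu$ satisfies $\bar YV_\lambda\subseteq V_{\lambda+\mu}$, so $N$ is unipotent. The map $Y\mapsto Y0$ is a graded isomorphism of $\mathfrak n$ onto a subspace $\mathcal T\subseteq V$. The map

$$\Psi:\mathfrak n\times\mathcal T^\perp\to V,\qquad (Y,v)\mapsto\exp(Y)v,\tag{2.1}$$

commutes with dilations and has invertible differential at $0$. Hence it is a diffeomorphism. For graded $E$ we set

$$\mathfrak n^E=\{Y\in\mathfrak n:\bar YE\subseteq E\},\qquad \mathfrak n_E=\{Y\in\mathfrak n^E:Y0\in E\},$$

and define $\gamma=\gamma(p,q)\ge0$ by (1.2). A connected subgroup normalized by the dilations is called *graded*. It is again a graded action, and its exponent (1.2) is at most $\gamma$.

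**Example 2.2.** Let $N$ be any graded nilpotent group. Take a finite-dimensional space of polynomials on $N$ that contains the constants and the coordinate functions and is invariant under left translations and dilations. The functionals with value $1$ at the constant $1$ form an affine space, in which we take evaluation at $e$ as origin. Then $N$ is a graded action on this space. The systems of [21] arise when $N$ is abelian with equal weights.

After rescaling $t$, we assume that all weights are at least $1$. By [18], $N$ then has a left-invariant metric $\varrho$ that conjugation by $a_t$ multiplies by $2^{-t}$. Let $U$ be the closed ball of radius $3$ about $e$. A $2^{-t}$-separated subset of $U$ has $O(2^{t\mathsf h(\mathfrak n)})$ elements.

### 2.2. Decoupling constants

Fix $R>0$. A *family of level* $T\in\mathbb N_0$ consists of a $2^{-T}$-separated set $\Theta\subseteq U$ and functions $f_\theta\in L^p$ with $\operatorname{spec}f_\theta\subseteq\theta a_T(RB)$. We write

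$$f=\sum_{\theta\in\Theta}f_\theta,\qquad \|f\|_\Theta=\Big(\sum_{\theta\in\Theta}\|f_\theta\|_p^q\Big)^{1/q}.$$

Let $D(T)$ be the best constant in $\|f\|_p\le D(T)\|f\|_\Theta$, and put

$$\Gamma=\Gamma(p,q)=\limsup_{T\to\infty}\frac{\log D(T)}{T}.$$

Changing $R$, the radius of $U$ or the separation by a constant factor does not affect $\Gamma$. Indeed, one can lower the level by a constant and split $\Theta$ into boundedly many pieces. We therefore allow $R$ to be enlarged a bounded number of times.

**Lemma 2.3.** *For fixed $q$, the exponent $\Gamma(p,q)$ is a convex function of $1/p\in[0,1]$.*

*Proof.* Let $\phi\in C_c^\infty$ equal $1$ on $RB$. Up to enlarging $R$, the constant $D(T)$ is comparable to the supremum over $\Theta$ of the norms of

$$(g_\theta)\mapsto\sum_\theta\mathcal F^{-1}\big(\phi\circ(\theta a_T)^{-1}\cdot\widehat{g_\theta}\big)$$

from $\ell^q(L^p)$ to $L^p$. The claim follows by the Riesz–Thorin theorem. ∎

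We organize each family into a tree. Put $\Theta_T=\Theta$, and let $\Theta_t$ be a maximal $2^{-t}$-separated subset of $\Theta_{t+1}$. Give each point of $\Theta_{t+1}$ a parent in $\Theta_t$ within distance $2^{-t}$. For a node $\tau\in\Theta_t$, let $f_\tau$ be the sum of the $f_\theta$ over its descendants. These lie within distance $2^{1-t}$ of $\tau$, so $(f_\tau)_{\tau\in\Theta_t}$ is a family of level $t$.

*Rescaling at* $\tau$ means applying $(\tau a_t)^{-1}$ to the frequencies. It turns the descendants of $\tau$ into a family of level $T-t$, and it acts on the space variable by $x\mapsto a_t\bar\tau^\top x$. Consequently, uniformly in $t\le T$,

$$\|f\|_p\le2^{\Gamma t+o(T)}\|f\|_{\Theta_t},\qquad \|f\|_{\Theta_t}\le2^{\Gamma(T-t)+o(T)}\|f\|_\Theta.\tag{2.2}$$

**Lemma 2.4.** *Let $\gamma'\ge0$, $k^*\in\mathbb N$ and $\mathcal E\subseteq\{0,\dots,T\}$. Suppose that for every node $\tau$ of level $t\le T-k^*$ with $t\notin\mathcal E$ there is $1\le k\le k^*$ such that*

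$$\|f_\tau\|_p\le2^{\gamma'k}\Big(\sum_\sigma\|f_\sigma\|_p^q\Big)^{1/q},$$

*where $\sigma$ runs over the descendants of $\tau$ of level $t+k$. Then $\|f\|_p\le C^{1+k^*+\#\mathcal E}\,2^{\gamma'T}\|f\|_\Theta$.*

*Proof.* Iterate the hypothesis. At the remaining nodes use the triangle inequality, noting that each node has boundedly many children. ∎

### 2.3. The lower bound

**Proposition 2.5.** *For every $R>0$ and every unit neighborhood in $N$, there are nonzero families of every level $T$, with $\Theta$ in that neighborhood and $\widehat{f_\theta}$ smooth, such that $\|f\|_p\gtrsim2^{\gamma T}\|f\|_\Theta$.*

*Proof.* Fix $E$ attaining (1.2), and put $h_1=\mathsf h(\mathfrak n_E)$ and $h_2=\mathsf h(\mathfrak n^E)$. Let $Z$ be a $2^{-T}$-separated subset of a small ball in $\exp\mathfrak n_E$ with $\#Z\asymp2^{Th_1}$. Choose $J=\lceil c2^{T(h_2-h_1)}\rceil$ independent Haar-random points $y_j$ in a small ball in $\exp\mathfrak n^E$. The expected number of pairs $y_jz$, $y_{j'}z'$ with $j\ne j'$ and distance below $2^{-T}$ is $O(cJ\#Z)$. For small $c$ we can thus discard at most half of the points to obtain a separated set $\Theta=\bigcup_jy_jZ_j$.

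Let $P_E$ be the orthogonal projection onto $E$, and put $\varepsilon=c2^{-\Lambda T}$ and $l=\dim E^\perp$. Let $\widehat{f_\theta}$ be the image of a fixed smooth probability density on $\frac R2B$ under the map

$$\xi\mapsto\theta0+\bar\theta a_TP_E\xi+\varepsilon(1-P_E)\xi .$$

This defines a family of level $T$. Since $\bar\theta E=E$, we have $\|f_\theta\|_p\asymp(2^{T\mathsf h(E)}\varepsilon^{-l})^{1/p}$.

For $\theta\in y_jZ_j$, the spectrum of $f_\theta$ lies in $y_j0+(E\cap CB)+\varepsilon RB$. Hence $|\sum_{\theta\in y_jZ_j}f_\theta|\gtrsim\#Z_j$ on the set $\{|P_Ex|\le c',\ |x|\le c'/\varepsilon\}$. Multiply these sums by random signs. Khintchine's inequality gives signs for which $\|f\|_p\gtrsim J^{1/2}\#Z\,\varepsilon^{-l/p}$. Dividing by $\|f\|_\Theta$ proves the claim. ∎

### 2.4. Families near a subvariety

Let $\mathcal P$ be the space of polynomials on $N$ of weighted degree at most $(d+1)^3\Lambda$, with a fixed norm. It is invariant under left translations.

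**Lemma 2.6.** *Suppose that $\Gamma\le\gamma$ holds for all proper graded subgroups of $N$, and let $\gamma'>\gamma$. There are $k_1\in\mathbb N$ and $\nu>0$ with the following property. If $P\in\mathcal P$ has norm one, then every family of level $k_1$ with $\Theta\subseteq\{|P|\le\nu\}$ satisfies $\|f\|_p\le2^{\gamma'k_1}\|f\|_\Theta$.*

*Proof.* Fix $\gamma''\in(\gamma,\gamma')$.

**Step 1.** Let $P_0\in\mathcal P$ be homogeneous of positive degree and of norm one. Its stabilizer $N_0=\{y:P_0(y\,\cdot)=P_0\}$ is algebraic, hence connected, and it is a proper graded subgroup. So there is $k$ such that families of level $k$ within distance $2^{-k}$ of $N_0$ have decoupling constant at most $2^{\gamma''k}$. If $P_1$ is close to $P_0$, $y\in U$, and $\|P_1(y\,\cdot)-P_1\|$ is small, then $y$ is within $2^{-k}$ of $N_0$.

By compactness we obtain $k^*$ and $\varepsilon>0$ with the following property. For each homogeneous $P_1$ of positive degree and norm one there is $k\le k^*$ such that families of level $k$ in $\{y:\|P_1(y\,\cdot)-P_1\|<\varepsilon\}$ have constant at most $2^{\gamma''k}$.

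**Step 2.** Put $P_{n,t}(y)=P(na_tya_{-t})$. Let $\mu(n,t)$ be the least degree of a homogeneous component of $P_{n,t}$ of maximal norm. It is nonincreasing in $t$. Let $\ell$ be a large integer. If $\nu$ is small in terms of $k_1$ and $\ell$, then $\mu(\theta,t)>0$ for $\theta\in\Theta$ and $t\le k_1+\ell$.

Split $\Theta$ according to the function $\mu(\theta,\cdot)$ on $\mathbb Z\cap[-\ell,k_1+\ell]$. There are $O((k_1+\ell)^C)$ classes, and we build a tree on each. In one class, for all but $O(\ell)$ levels $t$, the numbers $\mu(\theta,t-\ell)$ and $\mu(\theta,t+\ell)$ have a common value $\mu$. At such a level, all other components of $P_{\theta,t}$ are smaller than the one of degree $\mu$ by a factor $2^{-c\ell}$.

Let $\tau$ be a node of such a level, and let $P_1$ be the normalized component of degree $\mu$ of $P_{\tau,t}$. For a descendant $\theta$ put $y=a_{-t}\tau^{-1}\theta a_t$, so that $P_{\theta,t}=P_{\tau,t}(y\,\cdot)$. Then $P_1(y\,\cdot)$ is within $O(2^{-c\ell})$ of a homogeneous polynomial of degree $\mu$. Since $P_1(y\,\cdot)-P_1$ has lower degree, its norm is $O(2^{-c\ell})$. This is less than $\varepsilon$ once $\ell$ is fixed large enough.

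Step 1 and Lemma 2.4 now bound the decoupling constant by $O\big((k_1+\ell)^CC^{\ell+k^*}2^{\gamma''k_1}\big)$. This is at most $2^{\gamma'k_1}$ for large $k_1$. ∎

## 3. Entropy profiles of finite sets

In this section we attach to a finite set a function on the subspaces of $V$, and we prove the three estimates for it that drive the main argument.

### 3.1. Entropy at a convex body

Let $x$ be uniformly distributed in a finite set $X\subseteq\mathbb Z^d$. For a symmetric convex body $K$, let $u_K$ be independent and uniform in $K$. Let $\Phi(K)$ be the differential entropy of $x+u_K$. If $K$ is a rectangular box, let $c_K$ be the product of the Cauchy probability densities whose widths are the sides of $K$. The following lemma is proved in Appendix B.

**Lemma 3.1.** *With errors depending only on $d$, the following hold.*

(i) *$\Phi(B)=\log\#X+O(1)$ and $\Phi(K)\le\log|X+K|$. If $K\subseteq K'$, then $-O(1)\le\Phi(K')-\Phi(K)\le\log(|K'|/|K|)+O(1)$.*

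(ii) *$\Phi(K\cap K')+\Phi(K+K')\le\Phi(K)+\Phi(K')+O(1)$.*

(iii) *If $K\subseteq K'$ are boxes with the same axes and $0\le F\in L^1$ is nonzero, then*

$$\mathbb E\log(F*c_K)(x)+\Phi(K)\le\mathbb E\log(F*c_{K'})(x)+\Phi(K')+O(1)\le\log\|F\|_1+O(1).$$

Fix a large integer $k$. For $r\in\mathbb R$ and a subspace $W$, define

$$\Pi_r(W)=(2^rB\cap W)+(2^{r+k}B\cap W^\perp),\qquad \kappa_r(W)=\frac{\Phi(2^{r+k}B)-\Phi(\Pi_r(W))}{k}.$$

A *profile* is a function $\kappa$ on the subspaces of $V$ such that $\kappa(0)=0$,

$$0\le\kappa(W')-\kappa(W)\le\dim W'-\dim W\qquad\text{for } W\subseteq W',$$

and $\kappa$ is *supermodular*, that is, $\kappa(W+W')+\kappa(W\cap W')\ge\kappa(W)+\kappa(W')$. The model case is $\kappa_E(W)=\dim(E\cap W)$.

The intersection and the sum of $\Pi_r(W)$ and $\Pi_r(W')$ are comparable to $\Pi_r(W+W')$ and $\Pi_r(W\cap W')$, respectively. By Lemma 3.1, $\kappa_r$ therefore satisfies the conditions for a profile up to errors $O_{W,W'}(1/k)$. Also, $|\kappa_r|\le d+O(1/k)$.

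### 3.2. Volume growth and orthogonality

The first estimate involves only the $N$-invariant subspaces $V_{>\lambda}=\bigoplus_{\mu>\lambda}V_\mu$.

**Lemma 3.2.** *For $r_1\in\mathbb R$ and $t\ge k$,*

$$\Phi(2^{r_1}B)-\Phi(2^{r_1}a_tB)\le t\int_0^\Lambda\kappa_{r_1-\lambda t}(V_{>\lambda})\,d\lambda+O(t/k+k).$$

*Proof.* Put $K_r=2^{r_1}a_tB+2^rB$. The body $K_r\cap2^{r+k}B$ contains a fixed multiple of $\Pi_r(V_{>(r_1-r-k)/t})$, and $K_r+2^{r+k}B$ is comparable to $K_{r+k}$. Lemma 3.1 gives

$$\Phi(K_{r+k})-\Phi(K_r)\le k\,\kappa_r(V_{>(r_1-r-k)/t})+O(1).$$

Integrate over $r\in[r_1-\Lambda t,r_1]$ and divide by $k$. The left side telescopes up to $O(k)$. Removing the shift by $k$ in the subspace changes the integrand only on a set of measure $O(k)$. ∎

The second estimate involves the subspaces $W_\lambda=\mathcal T+V_{\le\lambda}$.

**Lemma 3.3.** *Let $t\ge k$, $n\in U$ and $\rho\ge2$. Let $g\in L^2$ have spectrum in the union of the sets $\theta a_t(RB)$ with $\varrho(\theta,n)\le2^{-k}$. If $\sup_{x+\rho B}|g|\ge1/\rho$ for all $x\in X$, then*

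$$t\int_0^\Lambda\big(\kappa_{\lambda t}(V)-\kappa_{\lambda t}(\bar nW_\lambda)\big)\,d\lambda\le\log\frac{\|g\|_2^2}{\#X}+O(t/k+k+\log\rho).$$

*Proof.* **Step 1.** By (2.1), $\operatorname{spec}g\subseteq n\Psi(\Omega)$, where $\Omega=\{|Y|\le C2^{-k}\}\times a_t(CB\cap\mathcal T^\perp)$. On this convex set, the differential of $\Psi$ differs from its value at $0$ by $O(2^{-k})$. Hence two points of $\operatorname{spec}g$ at distance $O(2^{-r})$ differ by

$$\bar n(Y0+v)+O(2^{-r-k}),\qquad |Y|+|v|\lesssim2^{-r},\quad v\in a_t(2CB).$$

The components of $v$ of weight $\lambda>(r+k)/t$ are $O(2^{-r-k})$. So the difference lies in a fixed multiple of the polar body of $\Pi:=\Pi_r(\bar nW_{(r+k)/t})$.

**Step 2.** Use orthonormal coordinates adapted to the flag $(\bar nW_\lambda)_\lambda$, so that $\Pi$ is comparable to a coordinate box. Split $g=\sum_\omega g_\omega$ by restricting $\widehat g$ to the grid cubes $\omega$ of side $2^{-r}$. Let $c_r$ be the Cauchy kernel of the cube of side $2^r$, and put

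$$F_r=\sum_\omega|g_\omega|^2,\qquad G_r=\mathbb E\log(F_r*c_r)(x)+\Phi(2^rB).$$

Step 1 and Lemma A.1(i) give $F_r*c_r\lesssim F_r*c_\Pi$. Lemma A.1(ii) gives $F_r*c_{r+k}\lesssim F_{r+k}*c_{r+k}$. Applying Lemma 3.1(iii) to $\Pi\subseteq C2^{r+k}B$, we obtain

$$G_r\le G_{r+k}-\big(\Phi(\Pi)-\Phi(2^rB)\big)+O(1)=G_{r+k}-k\big(\kappa_r(V)-\kappa_r(\bar nW_{(r+k)/t})\big)+O(1).$$

For $0\le r_0\le k$, the hypothesis on $g$ and Lemma A.1(i) imply $G_{r_0}\ge\log\#X-O(k+\log\rho)$. For every $r$ we have $G_r\le\log\|g\|_2^2+O(1)$. Sum over the $r\in r_0+k\mathbb N_0$ below $\Lambda t$, and average over $r_0$. The shift by $k$ is removed as in Lemma 3.2. ∎

### 3.3. Generic position

For a profile $\kappa$ and $n\in N$, write

$$\mathcal A(\kappa)=\int_0^\Lambda\kappa(V_{>\lambda})\,d\lambda,\qquad \mathcal B(\kappa,n)=\int_0^\Lambda\big(\kappa(V)-\kappa(\bar nW_\lambda)\big)\,d\lambda.$$

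**Lemma 3.4.** *Let $\kappa$ be a profile, and suppose that no nonzero $P\in\mathcal P$ vanishes at all of $n_1,\dots,n_M$. Then for some $i$,*

$$\Big(1-\frac2p\Big)\mathcal A(\kappa)-\mathcal B(\kappa,n_i)\le2\gamma-\Big(1-\frac2q\Big)\mathsf h(\mathfrak n).$$

*Proof.* **Step 1.** For a subspace $W$ and $u\in[0,1]$, put

$$m_W(u)=\sup_{E\subseteq W}\big(\kappa(E)-u\dim E\big).$$

This function is piecewise linear, with $m_W(0)=\kappa(W)$ and $m_W(1)=0$. If $u$ is not a break point, all near-maximizers have dimension $-m_W'(u)$. By supermodularity, the sum of two near-maximizers is again one, so they coincide. Hence there is a unique maximizer $E_u^W$, and it is constant between break points.

Write $E_u=E_u^V$. Supermodularity shows that $E_u+E_u^W$ is a maximizer for $V$, so $E_u^W\subseteq E_u$. Therefore

$$\kappa(W)=\int_0^1\dim E_u^W\,du\le\int_0^1\dim(E_u\cap W)\,du,\quad\text{with equality for }W=V.\tag{3.1}$$

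**Step 2.** Let $\mathcal G(E,n)=(1-\frac2p)\mathcal A(\kappa_E)-\mathcal B(\kappa_E,n)$ and $\mathcal G(E)=\min_n\mathcal G(E,n)$. The minimum is attained wherever finitely many nonzero minors do not vanish. There are at most $d+1$ subspaces $E_u$ and at most $d+1$ subspaces $W_\lambda$, so the product of the relevant minors belongs to $\mathcal P$. Thus some $n_i$ satisfies $\mathcal G(E_u,n_i)=\mathcal G(E_u)$ for almost all $u$. By (3.1), the quantity to be estimated is at most $\max_E\mathcal G(E)$.

The function $\mathcal G$ is supermodular, takes finitely many values, and is invariant under all $\bar n$ and $a_t$. The sum of two maximizers is a maximizer. So the largest maximizer $E$ is graded and satisfies $\mathfrak n^E=\mathfrak n$. For this subspace,

$$\mathcal A(\kappa_E)=\mathsf h(E),\qquad \mathcal B(\kappa_E,n)=\mathsf h(E)-\mathsf h(E\cap\mathcal T)=\mathsf h(E)-\mathsf h(\mathfrak n_E).$$

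Hence $\mathcal G(E)=\mathsf h(\mathfrak n_E)-\frac2p\mathsf h(E)$, and the claim follows from (1.2). ∎

## 4. Sharp decoupling

This section proves the decoupling theorem. Until Theorem 4.6 we assume the following, with the aim of reaching a contradiction.

* (A1) $\Gamma\le\gamma$ holds for all proper graded subgroups of $N$.
* (A2) $2\le q<p<\infty$, and $\Gamma(\cdot,q)$ is differentiable as a function of $1/p$ at this point. We denote the derivative by $-\beta$.
* (A3) $\Gamma>\gamma$.

### 4.1. Extremizers

All objects now depend on an integer $m\to\infty$, and we pass to subsequences freely. We write $A\lessapprox A'$ for $A\le2^{o(m)}A'$, and $A\approx A'$ if this holds in both directions. A subset $X'\subseteq X$ is *substantial* if $\#X'\approx\#X$. A function $g$ is *large near* $X$ if, for some $\rho\approx1$, we have $\sup_{x+\rho B}|g|\ge1/\rho$ for all $x\in X$. If $g$ also has bounded spectrum, Lemma A.1(iii) gives

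$$(\#X)^{1/u}\lessapprox\|g\|_u\qquad(1\le u<\infty).\tag{4.1}$$

**Definition 4.1.** An *extremizer of length* $S$ is a pair $(f,X)$ consisting of a family of level $T=Sm+o(m)$ and a set $X\subseteq\mathbb Z^d$ with $1\le\#X\le2^{O(m)}$, such that $f$ is large near $X$ and

$$2^{\Gamma T}\|f\|_\Theta\lessapprox(\#X)^{1/p}.$$

The set $X$ can always be replaced by a substantial subset.

We localize as follows. For a tiling of $V$ by cubes $I$ of side $2^{\Lambda t}$, choose functions $\eta_I$ with spectrum in $2^{-\Lambda t}B$ such that $|\eta_I|\ge1$ on $3I$ and $\sum_I|\eta_I|^p\lesssim1$. Multiplication by $\eta_I$ preserves families of level $t$. Since $q\le p$, Minkowski's inequality gives

$$\sum_I\|\eta_If\|_{\Theta_t}^p\lesssim\|f\|_{\Theta_t}^p.\tag{4.2}$$

**Lemma 4.2.** *Extremizers of every length $S\in\mathbb N$ exist.*

*Proof.* Choose levels $T\to\infty$ and families with $\|f\|_p\ge2^{\Gamma T-o(T)}\|f\|_\Theta$, and put $m=\lfloor T/S\rfloor$. By (4.2) with $t=T$, some cube satisfies $\|f\|_{L^p(I)}\gtrapprox2^{\Gamma T}\|\eta_If\|_\Theta$. Replace $f$ by $\eta_If$. Sort the unit cubes in $I$ by the dyadic size of $\sup|f|$. Only $O(m)$ sizes contribute. Keep the dominant one and normalize $f$. ∎

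Call $X'$ *close to* $X$ if $\#X'\approx\#X$ and $X'\subseteq a_j\bar n^\top X+\rho B$ for some $j=o(m)$, $n\in U$ and $\rho\approx1$.

**Lemma 4.3.** *Let $(f,X)$ be an extremizer. There are a set $X'$ close to $X$ and extremizers $(f^{(i)},X')$, $1\le i\le M$, of the same length, whose index sets shrink to points $n_i\in U$ as $m\to\infty$. No nonzero $P\in\mathcal P$ vanishes at all the $n_i$.*

*Proof.* Fix $\gamma'\in(\gamma,\Gamma)$, and take $k_1$ and $\nu$ from Lemma 2.6. Let $\Delta=o(m)$, $\Delta\ge1$, bound $\log\rho$ and the error exponents in Definition 4.1 and (2.2). Put $\ell=\lceil\sqrt{m\Delta}\,\rceil$, so that $\Delta=o(\ell)$ and $\ell=o(m)$. Tile $V$ by cubes $I$ of side $2^{2\Lambda\ell}$, and set

$$\Sigma_I=\big\{\sigma\in\Theta_{2\ell}:\ \sup\nolimits_{3I}|f_\sigma|\ge(2\rho\,\#\Theta_{2\ell})^{-1}\big\}.$$

Then $\sum_{\sigma\in\Sigma_I}f_\sigma$ is large near $X\cap I$. For $j\le\ell$ and $\sigma_0\in\Sigma_I$, let $Z(j,\sigma_0)$ be the part of $a_{-j}\sigma_0^{-1}\Sigma_Ia_j$ within distance $2$ of $e$. Call $I$ *narrow* if each of these sets is contained in $\{|P|\le\nu\}$ for some $P\in\mathcal P$ of norm one.

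For narrow $I$, build a tree on the family $(\eta_If_\sigma)_{\sigma\in\Sigma_I}$. Apply Lemmas 2.6 and 2.4 to its first $\ell$ levels, and (2.2) to the other $\ell$ levels. With (4.1), this gives

$$\#(X\cap I)^{1/p}\le2^{(\gamma'+\Gamma)\ell+O(\Delta)}\|\eta_If\|_{\Theta_{2\ell}}.$$

By (2.2) and extremality, $\|f\|_{\Theta_{2\ell}}\le2^{-2\Gamma\ell+O(\Delta)}(\#X)^{1/p}$. By (4.2), the narrow cubes therefore contain a fraction at most $2^{p(\gamma'-\Gamma)\ell+O(\Delta)}=o(1)$ of $X$.

If $I$ is not narrow, some $Z(j,\sigma_0)$ lies in none of the sets $\{|P|\le\nu\}$. A sufficiently fine net in it consists of $M=O(1)$ points $a_{-j}\sigma_0^{-1}\sigma_ia_j$, at one of which $|P|\ge\nu/2$, for every $P$ of norm one. There are $2^{O(\ell)}$ possible tuples $(j,\sigma_0,\dots,\sigma_M)$, so a single tuple occurs on a substantial subset of $X$. Each $f_{\sigma_i}$ is large near this subset.

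Let $f^{(i)}$ be $f_{\sigma_i}$ rescaled by $(\sigma_0a_j)^{-1}$. Let $X'$ consist of lattice points nearest to the image of the subset under $a_j\bar\sigma_0^\top$. All distortions are $2^{O(\ell)}\approx1$, and the index set of $f^{(i)}$ has diameter $O(2^{-\ell})$. Along a subsequence, the net points converge. ∎

### 4.2. The rate of volume growth

Assumption (A2) enters through the next lemma. Put

$$\Xi=\Big(1-\frac2q\Big)\mathsf h(\mathfrak n)+\Big(1-\frac2p\Big)\beta-2\Gamma.$$

**Lemma 4.4.** *Let $(f,X)$ be an extremizer of length $S$, and let $t=sm$ with an integer $1\le s<S$.*

(i) *There is a family $g=\sum_{\tau\in\Theta_t}g_\tau$ of level $t$ that is large near a substantial subset of $X$ and satisfies $\|g\|_2^2\lessapprox2^{\Xi t}\#X$.*

(ii) *There is an extremizer $(f',X')$ of length $S-s$ such that, for some $\tau\in\Theta_t$ and $\rho'\approx1$,*

$$X'\subseteq a_t\bar\tau^\top X+\rho'B,\qquad \#X'\approx2^{(\beta-\mathsf h(V))t}\,\#X.$$

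*Proof.* **Step 1.** Choose $\eta$ with spectrum in $B$ such that $\sum_{z\in\mathbb Z^d}\eta(\cdot-z)=1$ and $|\eta(y)|\lesssim e^{-|y|^{1/2}}$. The inverse Fourier transform of a suitable Gevrey bump function will do. For $\tau\in\Theta_t$ and $z\in\mathbb Z^d$, put $\mathcal L_\tau=a_t\bar\tau^\top$ and

$$f_{\tau,z}(x)=\eta(\mathcal L_\tau x-z)f_\tau(x),\qquad b_{\tau,z}=\sup\{|f_\tau(x)|:|\mathcal L_\tau x-z|\le m^3\}.$$

Bernstein's inequality and extremality give $\|f_\tau\|_\infty\le2^{O(m)}$. Hence

$$|f_{\tau,z}(x)|\lesssim\big(b_{\tau,z}+2^{-m^{5/4}}\big)(1+|\mathcal L_\tau x-z|)^{-d-1}.$$

Discard the pairs for which $b_{\tau,z}\le2^{-Cm}$ or $\operatorname{dist}(z,\mathcal L_\tau(X+\rho B))>m^3$. For large $C$, this changes $f$ by less than $1/(2\rho)$ on $X+\rho B$.

Sort the remaining pairs by the dyadic size $b$ of $b_{\tau,z}$. Then sort the nodes $\tau$ by the dyadic size of the number of their pairs. One of the $O(m^2)$ classes yields a function

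$$g=\sum_{\tau\in\Theta'}g_\tau,\qquad g_\tau=\sum_{z\in Z_\tau}f_{\tau,z},$$

that is large near a substantial subset of $X$. Let $J=\#\Theta'$, and define the bounded number $y$ by $2^{\mathsf h(V)t}\#Z_\tau\asymp2^{yt}\#X$. The pointwise bound above, and (4.1) in rescaled coordinates, give

$$\|g_\tau\|_u\lesssim b\,(2^{yt}\#X)^{1/u}\quad(1\le u<\infty),\qquad b\,(2^{yt}\#X)^{1/p}\lessapprox\|f_\tau\|_p.$$

**Step 2.** Decoupling $g$ in $L^u$ and using (4.1), we obtain for every fixed $u$ that

$$1\lessapprox2^{(\Gamma(u,q)+y/u)t}J^{1/q}b.$$

On the other hand, (2.2) and extremality give $2^{\Gamma t}\|f\|_{\Theta_t}\lessapprox(\#X)^{1/p}$. Hence

$$2^{(\Gamma+y/p)t}J^{1/q}b\lessapprox1.$$

So for every limit point $y$, the function $\Gamma(u,q)+y/u$ is minimal at $u=p$. By (A2), it follows that

$$y=\beta+o(1),\qquad J^{1/q}b\approx2^{-(\Gamma+\beta/p)t}.\tag{4.3}$$

**Step 3.** By (2.1), the spectra of the $g_\tau$ have bounded overlap. Thus

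$$\|g\|_2^2\lesssim J^{1-2/q}(J^{1/q}b)^2\,2^{yt}\#X.$$

Since $J\lesssim2^{\mathsf h(\mathfrak n)t}$, assertion (i) follows from (4.3).

For (ii), choose $\tau\in\Theta'$ for which the $\ell^qL^p$ norm of its descendants is least. By extremality and (4.3), this norm is at most

$$J^{-1/q}\|f\|_\Theta\lessapprox2^{-\Gamma(T-t)}\,b\,(2^{\beta t}\#X)^{1/p}.$$

Let $f'$ be $f_\tau/b$ rescaled at $\tau$, and let $X'=Z_\tau$. Rescaling multiplies $L^p$ norms by $2^{-\mathsf h(V)t/p}$, so $(f',X')$ is an extremizer. ∎

The following proposition shows that volume grows backwards more slowly than $\beta$. We use the logarithmic average

$$\langle F\rangle=\frac1L\int_{e^L}^{e^{2L}}F(s)\,\frac{ds}{s}.$$

**Proposition 4.5.** *Let $c=\Gamma-\gamma$, and let $L$ be sufficiently large. For every extremizer $(f,X)$ of length $S>e^{2L}$ there is an extremizer $(f',X')$ of length $S$, with $X'$ close to $X$, such that*

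$$\big\langle\log|X'+2^{sm}B|-\log|X'+2^{sm}a_mB|\big\rangle\le(\beta-c)m.$$

*Proof.* **Step 1.** Apply Lemma 4.3, and put $f'=f^{(1)}$. Then apply Lemma 4.4(i) to each $(f^{(i)},X')$ and each integer $s\le e^{2L}$, each time replacing $X'$ by the substantial subset obtained.

We shrink $X'$ once more. Run through the multiples $r$ of $\lfloor\sqrt m\rfloor$ up to $e^{2L}m$ in increasing order. At each step, delete whole dyadic cubes of side $2^r$ so that the occupied ones contain the same number of points up to a factor $2$. The total loss is $m^{O(\sqrt m)}\approx1$. The entropy of the final set satisfies

$$\Phi(2^rB)=\log|X'+2^rB|+o(m)\qquad(0\le r\le e^{2L}m).\tag{4.4}$$

**Step 2.** Form $\kappa_r$ from the final set $X'$, and define

$$\kappa(W)=\lim_k\lim_m\langle\kappa_{sm}(W)\rangle,$$

with both limits taken along free ultrafilters. This is a profile. Put

$$G_i(s)=\int_0^\Lambda\big(\kappa_{\lambda sm}(V)-\kappa_{\lambda sm}(\bar n_iW_\lambda)\big)\,d\lambda.$$

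For fixed $k$ and large $m$, the index set of $f^{(i)}$ lies within $2^{-k}$ of $n_i$. Lemma 3.3, applied to the functions $g$ from Step 1, gives $G_i(s)\le\Xi+O(1/k)+o(1)$ for integers $s\le e^{2L}$.

Substituting $r=\lambda sm$ shows that $G_i(s)=G_i(\lfloor s\rfloor)+O(1/s)$. Moreover, replacing $s$ by $\lambda s$ changes the average of a bounded function by $O(|\log\lambda|/L)$. Averaging over $s$ and passing to the limits, we obtain

$$\mathcal B(\kappa,n_i)\le\Xi+O(1/L)\qquad\text{for all } i.$$

Lemma 3.4 now gives $(1-\frac2p)(\mathcal A(\kappa)-\beta)\le-2c+O(1/L)$. Thus $\mathcal A(\kappa)\le\beta-2c+O(1/L)$ for large $L$.

**Step 3.** By (4.4) and Lemma 3.1(i), the average in the statement is at most

$$\langle\Phi(2^{sm}B)-\Phi(2^{sm}a_mB)\rangle+o(m).$$

Apply Lemma 3.2 with $t=m$ and $r_1=sm$. Shifting $s$ by $\lambda\le\Lambda$ changes the average of a bounded function by $O(1/L)$. Hence the limit in $m$ of this quantity divided by $m$ is at most $\mathcal A(\kappa)+O(1/L)$. The implied constants depend only on $d$ and $\Lambda$. For large $L$, the claim therefore holds along a subsequence. ∎

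### 4.3. The decoupling theorem

We have now assembled everything needed for the main result.

**Theorem 4.6.** *Let $N$ be a graded action and $2\le q\le p<\infty$. Then $\Gamma(p,q)=\gamma(p,q)$. More precisely, for every $\varepsilon>0$,*

$$2^{\gamma(p,q)T}\lesssim D(T)\lesssim_\varepsilon2^{(\gamma(p,q)+\varepsilon)T}.$$

*Proof.* The lower bound is Proposition 2.5. For the upper bound we use induction on $\dim N$, the trivial group being immediate. This gives (A1). By Lemma 2.3, $\Gamma(\cdot,q)$ is continuous on $(1,\infty)$ and differentiable outside a countable set. Since $\gamma$ is continuous, we may assume (A2). Suppose that (A3) holds, and take $c$ and $L\geq\Lambda$ as in Proposition 4.5.

Fix integers $J>de^{2L}/c$ and $S>J+e^{2L}$, and let $(f_0,X_0)$ be an extremizer of length $S$. For $1\le j\le J$, obtain $(f_j,X_j)$ from $(f_{j-1},X_{j-1})$ by applying Lemma 4.4(ii) with $s=1$, followed by Proposition 4.5. Then

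$$X_j\subseteq\mathcal LX_{j-1}+\rho B,\qquad \#X_j\approx2^{(\beta-\mathsf h(V))m}\#X_{j-1},$$

where $\rho\approx1$ and $\mathcal L=a_{m+o(m)}\bar n^\top$ with $n$ in a bounded subset of $N$. For $s\ge\Lambda$, it follows that

$$X_j+2^{sm}a_mB\subseteq\mathcal L\big(X_{j-1}+2^{sm+o(m)}B\big).$$

Therefore

$$\frac{|X_j+2^{sm}a_mB|}{\#X_j}\lessapprox2^{-\beta m}\,\frac{|X_{j-1}+2^{sm}B|}{\#X_{j-1}}.$$

Consider the potential $F_j=\langle\log|X_j+2^{sm}B|\rangle-\log\#X_j$. The last estimate and Proposition 4.5 give $F_j\le F_{j-1}-cm+o(m)$. But $-O(1)\le F_j\le de^{2L}m+O(1)$ for every $j$. This contradicts the choice of $J$. ∎

**Example 4.7.** For $q=2$, formula (1.2) simplifies to

$$\gamma(p,2)=\max_{N'}\Big[\tfrac12\mathsf h(\mathfrak n')-\tfrac1p\mathsf h(\operatorname{span}N'0)\Big],$$

where $N'$ runs over the graded subgroups. To see this, take $N'=\exp\mathfrak n_E$ in one direction and $E=\operatorname{span}N'0$ in the other. For the three-dimensional Heisenberg group and the polynomials of weighted degree at most $3$, one obtains

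$$\gamma(p,2)=\max\Big\{1-\frac2p,\ \frac32-\frac{11}p,\ 2-\frac{28}p\Big\}.$$

The three terms come from the center, the vertical planes and the whole group.

Unequal weights give mean value estimates in boxes, as considered in [1]. Let $\mathcal D\subseteq\mathbb N_0^n\setminus\{0\}$ be finite and contain the unit vectors. Suppose that $\mathcal D\cup\{0\}$ is closed under decreasing coordinates. Let $w\in(0,\infty)^n$, and write $w(I)=\sum_{i\in I}w_i$. For $I\subseteq I'\subseteq[n]=\{1,\dots,n\}$, let $\mathcal D(I,I')$ consist of the $\alpha\in\mathcal D$ whose support lies in $I'$ and meets $I$. Put $\mathcal K(I,I')=\sum_{\alpha\in\mathcal D(I,I')}w\cdot\alpha$.

**Corollary 4.8.** *For $s\in\mathbb N$, the number of solutions of*

$$\sum_{j=1}^sy_j^\alpha=\sum_{j=s+1}^{2s}y_j^\alpha\quad(\alpha\in\mathcal D),\qquad y_j\in\mathbb Z^n\cap\prod_i[1,P^{w_i}],$$

*equals $P^{\vartheta+o(1)}$ as $P\to\infty$, where*

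$$\vartheta=w([n])+\max_{I\subseteq I'}\big[(s-1)w(I')+s\,w(I)-\mathcal K(I,I')\big].$$

*Proof.* Let $N=\mathbb R^n$ act on $\mathbb R^{\mathcal D}$ as in Example 2.2, with weights $w$. Replace $E$ by its limit under a generic one-parameter group of coordinate scalings of $\mathbb R^n$. This preserves $\mathsf h(E)$ and does not decrease $\mathsf h(\mathfrak n^E)$ or $\mathsf h(\mathfrak n_E)$. So (1.2) is attained at a coordinate subspace, for which $\mathfrak n_E=\mathbb R^I$ and $\mathfrak n^E=\mathbb R^{I'}$. Such an $E$ contains $\mathbb R^{\mathcal D(I,I')}$, and this subspace has stabilizers at least as large. Hence $\vartheta=w([n])+2s\gamma(2s,2s)$.

For the upper bound, take $P=2^T$ and $\theta=(y_iP^{-w_i})_i$. Apply Theorem 4.6 to $f_\theta(x)=e^{2\pi i\langle\theta0,x\rangle}\phi(x)$, where $\phi$ is a Schwartz function with sufficiently small spectrum. Then $\|f\|_{2s}^{2s}/\|\phi\|_{2s}^{2s}$ is the number of solutions.

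For the lower bound, let the coordinates of $y_j$ outside $I'$ be independent of $j$. Let those in $I'\setminus I$ agree for $y_j$ and $y_{s+j}$. Only the equations in $\mathcal D(I,I')$ remain. By the Cauchy–Schwarz inequality, they have $\gtrsim P^{2s\,w(I)-\mathcal K(I,I')}$ solutions in the coordinates from $I$. ∎

## 5. Embeddings of coorbit spaces

This section uses Theorem 4.6 to compare the coorbit spaces of two nested dilation groups. Throughout, $2\le q\le p<\infty$.

### 5.1. Contractions at boundary frequencies

Matrix groups act on frequencies by $\xi\mapsto h\xi$, so they are the inverse transposes of the groups in [13, 14]. A closed group $H$ is *integrably admissible* with *frequency support* $\mathcal O$ if it acts properly and cocompactly on the open conull set $\mathcal O\subseteq\mathbb R^d$. For a continuous homomorphism $\chi:H\to\mathbb R^+$, we use the norm (1.1). There $Q\subseteq\mathcal O$ is compact, $(h_i)$ is uniformly discrete, and $\sup_i\|\mathcal F^{-1}\varphi_i\|_1<\infty$. Uniform discreteness means that the sets $h_iO$ are disjoint for some unit neighborhood $O$.

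*Remark.* We regard $\mathcal O$ as part of the data, because the uniqueness asserted in [14, Theorem 2.7] fails in this generality. The matrices $r\operatorname{diag}(1,a,a^2)$ with $r,a>0$ act properly and cocompactly both on $\{\xi_1\ne0,\ (\xi_2,\xi_3)\ne0\}$ and on $\{\xi_3\ne0,\ (\xi_1,\xi_2)\ne0\}$.

**Definition 5.1.** A *contraction* at $\xi\notin\mathcal O$ consists of a one-parameter subgroup $a_t=2^{-tA}$ of $H$ and a closed connected subgroup $N\le H$ such that:

1. $A$ is diagonalizable with nonnegative eigenvalues, and $A\xi=0$;
2. $a_t$ normalizes and contracts $N$, and no element $n\ne e$ of $N$ fixes $\xi$;
3. some $v\in V:=\operatorname{ran}A$ is fixed by $N$ and satisfies $\xi+v\in\mathcal O$.

Points of $\mathcal O$ have *depth* $0$. A point $\xi\notin\mathcal O$ has *depth at most* $j$ if it has a contraction such that all points near $\xi$ outside $N\ker A$ have depth at most $j-1$.

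The group $N$ of a contraction preserves each fiber $\zeta+V$ with $\zeta\in\ker A$. The maps $w\mapsto n(\xi+w)-\xi$ form a graded action on $V$, whose exponent (1.2) we denote by $\gamma_\xi$. Since $N$ is contracted, $\chi=1$ on $N$. Below, $B$ is the unit ball of $V$.

**Lemma 5.2.** *Let $\gamma'>\gamma_\xi$ and $R>0$. There is a compact neighborhood $Z$ of $\xi$ in $\ker A$ such that $\|f\|_p\lesssim2^{\gamma'j}\|f\|_\Theta$ for all $j$, whenever $\Theta\subseteq U$ is $2^{-j}$-separated and $\operatorname{spec}f_\theta\subseteq\theta(Z+a_j(RB))$.*

*Proof.* Such families are stable under passing to the nodes of a tree and under rescaling, with a single enlargement of $R$. By Lemma 2.4, it suffices to prove the bound $2^{\gamma'k}$ at one level $k$.

Choose $k$ large, and let $Z$ have radius $2^{-\Lambda k}$. For $\zeta\in Z$ we have $\theta\zeta-\zeta=\theta\xi-\xi+O(2^{-\Lambda k})$. So the projections of the spectra to $V$ along $\ker A$ are those of a family of level $k$ for the graded action. Apply Theorem 4.6 on each slice dual to $V$. Then integrate over the slices, using Minkowski's inequality. ∎

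### 5.2. The embedding theorem

Let $H_1\le H_2$ be integrably admissible, with frequency supports $\mathcal O_2\subseteq\mathcal O_1$. Contractions and depth refer to $H_2$. Assume that all points of $\mathcal O_1$ have finite depth. At each $\xi\in\mathcal O_1\setminus\mathcal O_2$, fix a contraction $(a_t^\xi,N^\xi)$ realizing its depth. Let $\chi:H_2\to\mathbb R^+$ be a continuous homomorphism.

Call an open set $\Omega$ *good* if the following hold for every compact $Q\subseteq\mathcal O_2$.

* (G1) The set $\{h\in H_2:hQ\cap\Omega\ne\emptyset\}$ is bounded in norm.
* (G2) For finite uniformly discrete families $(h_i)$ in $H_2$, and for $f_i\in L^p$ with $\operatorname{spec}f_i\subseteq h_iQ\cap\Omega$,
$$\Big\|\sum_if_i\Big\|_p\lesssim\Big(\sum_i\chi(h_i)^q\|f_i\|_p^q\Big)^{1/q}.$$
The constant depends on $(h_i)$ only through the neighborhood $O$.

Translates of good sets by $H_2$ are good. By a smooth partition of unity, a compact set covered by good sets has a good neighborhood. In (G2) we may assume that $Q$ has small diameter. Indeed, each $f_i$ can be split by a fixed partition of unity composed with $h_i^{-1}$.

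**Lemma 5.3.** *If $\log\chi(a_1^\xi)>\gamma_\xi$ for all $\xi\in\mathcal O_1\setminus\mathcal O_2$, then every point of $\mathcal O_1$ has a good neighborhood.*

*Proof.* We use induction on the depth. For depth $0$ the claim follows from properness. Let $\xi$ have positive depth, omit the superscripts, and fix $\gamma_\xi<\gamma'<\log\chi(a_1)$.

Choose $R$ large in terms of the contraction, and then $Z$ as in Lemma 5.2. Let $V'$ be a graded complement of $\mathfrak n\xi$ in $V$. After shrinking $Z$, the map $(\zeta,n,w)\mapsto n(\zeta+w)$ is a homeomorphism from $Z\times N\times V'$ onto $Z+V$, as in (2.1). Put

$$K=Z+\overline{\varepsilon(B\setminus a_1B)\cap V'}.$$

For small $Z$ and $\varepsilon$, this is a compact subset of $\mathcal O_1$ that misses $N\ker A$. So its points have smaller depth. By induction, $K'=UK$ has a good neighborhood $\Omega'\subseteq\ker A+RB$.

Let $\Theta_j$ be a maximal $2^{-j}$-separated subset of $U$. The set $N\ker A$ misses $\mathcal O_2$, because its points have noncompact stabilizers. Hence, for a small neighborhood $\Omega\subseteq Z+V$ of $\xi$,

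$$\Omega\cap\mathcal O_2\subseteq\bigcup_{j\ge0}\ \bigcup_{\theta\in\Theta_j}\theta a_jK'.$$

If $hQ$ meets $\theta a_jK'$, then $(\theta a_j)^{-1}h$ is bounded by (G1) for $\Omega'$. This proves (G1) for $\Omega$. It also shows that $hQ\subseteq\theta a_j\Omega'$ when $Q$ has small diameter.

For (G2), assign each $i$ with $f_i\ne0$ to one pair $(j,\theta)$ such that $h_iQ\subseteq\theta a_j\Omega'$. Let $f_{j,\theta}$ be the sum of the $f_i$ assigned to $(j,\theta)$. Rescaling and (G2) for $\Omega'$ give

$$\chi(a_j)\,\|f_{j,\theta}\|_p\lesssim\Big(\sum_{i\mapsto(j,\theta)}\chi(h_i)^q\|f_i\|_p^q\Big)^{1/q}.$$

Moreover, $\operatorname{spec}f_{j,\theta}\subseteq\theta(Z+a_j(RB))$. Apply Lemma 5.2 for each $j$, and sum the convergent series $\sum_j2^{\gamma'j}\chi(a_1)^{-j}$. ∎

We say that the coorbit space of $H_2$ *embeds* into that of $H_1$ if $\|f\|_{H_1,\chi}\lesssim\|f\|_{H_2,\chi}$ for all $f$ in the dense subspace $\mathcal F^{-1}C_c^\infty(\mathcal O_2)$.

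**Theorem 5.4.** *Let $H_1\le H_2$ and $\chi$ be as above, and let $2\le q\le p<\infty$.*

(i) *If $\log\chi(a_1^\xi)>\gamma_\xi(p,q)$ for every $\xi\in\mathcal O_1\setminus\mathcal O_2$, then the coorbit space of $H_2$ embeds into that of $H_1$.*

(ii) *If it embeds, then $\log\chi(a_1^\xi)\ge\gamma_\xi(p,q)$ for every $\xi\in\mathcal O_1\setminus\mathcal O_2$.*

*Proof.* (i) Let $(g_lQ_1)$ be the cover induced by $H_1$, with partition of unity $(\psi_l)$. Write $f=\sum_if_i$ according to the cover $(h_iQ)$ induced by $H_2$. As before, we may assume that $Q$ has small diameter. By Lemma 5.3, $Q_1$ has a good neighborhood. Rescaling by $g_l$ gives

$$\chi(g_l)^q\,\|\mathcal F^{-1}(\psi_l\widehat f\,)\|_p^q\lesssim\sum_{i:\,h_iQ\cap g_lQ_1\ne\emptyset}\chi(h_i)^q\|f_i\|_p^q.$$

By (G1), each set $h_iQ$ in this sum lies in $g_lQ_1'$, for a fixed compact set $Q_1'\subseteq\mathcal O_1$. By properness, each $i$ thus occurs for boundedly many $l$. Sum over $l$.

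(ii) Fix $\xi$, and let $Q'\subseteq\mathcal O_2$ be a small closed ball about $\xi+v$. Take the family of level $T$ from Proposition 2.5, with $R$ small and $\Theta$ close to $e$. Tensor its members with a fixed Schwartz function in the remaining variables, whose spectrum has radius $c2^{-\Lambda T}$. Then modulate them by $\xi+a_Tv$.

Since $N$ fixes $v$, the resulting functions satisfy $\operatorname{spec}f_\theta\subseteq\theta a_TQ'$. We still have $\|f\|_p\gtrsim2^{\gamma_\xi T}\|f\|_\Theta$. For large $T$, the spectrum of $f$ lies in a fixed compact subset of $\mathcal O_1$. The family $(\theta a_T)_{\theta\in\Theta}$ is uniformly discrete in $H_2$, uniformly in $T$. Therefore

$$2^{\gamma_\xi T}\|f\|_\Theta\lesssim\|f\|_p\lesssim\|f\|_{H_1,\chi}\lesssim\|f\|_{H_2,\chi}\lesssim\chi(a_1)^T\|f\|_\Theta.$$

Let $T\to\infty$. ∎

### 5.3. Examples

The first example shows that the full generality of Theorem 4.6 is needed for coorbit spaces.

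**Example 5.5.** Let $N\ne\{e\}$ be a graded action with $V_\Lambda\not\subseteq\mathcal T$. By Example 2.2, every nontrivial graded nilpotent group has such an action. On $\mathbb R\times V$ define

$$\widehat n(z,w)=(z,\bar nw+z\cdot n0),\qquad \widehat a_t(z,w)=(z,a_tw).$$

By (2.1), the groups $H_1=\mathbb R^+\cdot\{\widehat a_t:t\in\mathbb R\}$ and $H_2=\widehat NH_1$ are integrably admissible, with

$$\mathcal O_1=\{(z,w):z\ne0,\ w\ne0\},\qquad \mathcal O_2=\{(z,zw):z\ne0,\ w\notin N0\}.$$

Every point of $\mathcal O_1\setminus\mathcal O_2$ is an $H_2$-translate of $(\pm1,0)$. At these two points, $(\widehat a_t,\widehat N)$ is a contraction of depth one, with any nonzero $v\in V_\Lambda\cap\mathcal T^\perp$. The threshold for the embedding is thus $\log\chi(\widehat a_1)=\gamma(p,q)$.

For the unweighted spaces $\mathrm{Co}(L^p)$ we have $\log\chi(\widehat a_1)=(\frac12-\frac1p)\mathsf h(V)$. For instance, let the orbit be the elliptic paraboloid in $\mathbb R^{n+1}$ with $n\ge3$. Then $\mathsf h(V)=n+2$ and $\gamma(p,p)=\max\{\frac n2-\frac np,\ n-\frac{2n+2}p\}$. So the embedding holds for $2<p<\frac{2n}{n-2}$ and fails for $p>\frac{2n}{n-2}$.

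The second example has higher depth, and its target is a classical space.

**Example 5.6.** Let $H_2=\mathrm{GL}(n,\mathbb R)$ act by left multiplication on the $n\times l$ matrices, where $l\ge n\ge2$. Its frequency support consists of the matrices of rank $n$. Let $H_1=\mathbb R^+\cdot I$, whose coorbit spaces are the isotropic homogeneous Besov spaces.

Consider a matrix whose first $j$ rows are independent and whose other rows vanish. A contraction is given by $a_t=\operatorname{diag}(I_j,2^{-t}I_{n-j})$ and the lower block unipotent group. Nearby matrices outside $N\ker A$ have larger rank, so all nonzero matrices have finite depth. The graded action is by translations, and hence $\gamma_\xi=j(n-j)(1-\frac1p-\frac1q)$. For $\chi(h)=|\det h|^{-\alpha}$, with the $n\times n$ determinant, the threshold is therefore $\alpha=(n-1)(1-\frac1p-\frac1q)$.

## Appendix A. Auxiliary results

**Lemma A.1.** *Let $K$ be a box with polar body $K^\circ$.*

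(i) *If $\operatorname{spec}h$ lies in a translate of $CK^\circ$, then $|h|^2\lesssim|h|^2*c_K$.*

(ii) *If the $h_\omega$ have spectra in distinct grid cubes of side $2^{-r}$, then $|\sum_\omega h_\omega|^2*c_r\lesssim\sum_\omega|h_\omega|^2*c_r$.*

(iii) *If $\operatorname{spec}h\subseteq CB$, $\rho\ge1$ and $1\le u<\infty$, then $\sum_{x\in\mathbb Z^d}\sup_{x+\rho B}|h|^u\lesssim\rho^d\|h\|_u^u$.*

*Proof.* For (i) and (iii), write $h=h*\phi$ with a Schwartz function $\phi$ adapted to the spectrum, and use Hölder's inequality. For (ii), note that the band-limited function

$$\frac{\sin^2y}{y^2}+\frac{\cos^2y}{(y+\pi/2)^2}$$

is comparable to $(1+y^2)^{-1}$. So $c_r$ is comparable to a kernel with spectrum in $C2^{-r}B$. For this kernel, each $h_\omega$ interacts with boundedly many others. ∎

## Appendix B. Postponed proofs

*Proof of Lemma 3.1.* Tile $V$ by translates of a parallelepiped comparable to $K$, and let $H(K)$ be the Shannon entropy of the cell containing $x$. The cells of $x$ and $x+u_K$ determine each other up to boundedly many possibilities. Hence $\Phi(K)=H(K)+\log|K|+O(1)$. This gives (i), together with the fact that differential entropy is at most the logarithm of the volume of the support.

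For (ii), replace both bodies by their John ellipsoids and diagonalize these simultaneously. We may then take the bodies to be dyadic boxes with the same axes. The cells for $K\cap K'$ are determined by those for $K$ and $K'$. The cells for $K+K'$ are a common coarsening. Thus (ii) is the submodularity of Shannon entropy.

For (iii), take nested dyadic tilings, and let $\mu$ be the law of $x$. On each $K$-cell $I$, the function $F*c_K$ is comparable to a constant $F_I$. Since $c_K*c_{K'}\asymp c_{K'}$, we have $\sum_{I\subseteq I'}F_I|K|\lesssim|K'|\,F*c_{K'}$ on each $K'$-cell $I'$. Let $I$ and $I'$ be the cells containing $x$. Jensen's inequality gives

$$\mathbb E\log\frac{F_I\,|K|\,\mu(I')}{\mu(I)}\le\mathbb E\log\big(|K'|\,F*c_{K'}(x)\big)+O(1),$$

which is the first estimate. The second follows in the same way, with $V$ in place of the larger cell. ∎
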